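\documentclass[twoside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\PD}{PD}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Prescribing the homeomorphism type and the symplectic class]{Luttinger surgery and symplectic 4-manifolds with prescribed stable homeomorphism type and symplectic class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any closed oriented smooth 4-manifold and $a\in H^2(M;\RR)$ any class of positive square. We show that for all large $k$ of the correct parity, $M\#k(\CP^2\#\bCP^2)$ is homeomorphic to a minimal symplectic 4-manifold whose symplectic class is exactly $a$. We use this to determine the fundamental groups of closed symplectically aspherical manifolds. Apart from surface groups, they are the finitely presented groups which have a real 2-dimensional cohomology class of non-zero square.
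\end{abstract}

\maketitle

\section{Introduction}

Baldridge and Kirk \cite{BK} control the fundamental groups of symplectic 4-manifolds by Luttinger surgery (\cite{Lut,ADK}) on tori with nullhomotopic meridians. We bring this method together with an idea of Kotschick and Morita \cite{KM}, who make surface bundles flat by adding handles to the base, and obtain the following result (Theorem \ref{main} below). Here $e$ is the Euler characteristic and $\sigma$ the signature.

\medskip
\noindent{\bf Theorem.} {\em Let $M$ be a closed oriented smooth 4-manifold and let $a\in H^2(M;\RR)$ satisfy $a^2>0$. For every sufficiently large $k$ with $e(M)+\sigma(M)+2k\equiv 0 \pmod 4$ there are
\begin{itemize}
\item a minimal symplectic 4-manifold $(X,\omega)$, and
\item an orientation preserving homeomorphism $h:X\to M\#k(\CP^2\#\bCP^2)$
\end{itemize}
such that $[\omega]=h^*a$, where $a$ is extended by zero over the new summands.}
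\medskip

The inequality and the congruence are both necessary. By Taubes's theorem \cite{T1}, $h$ cannot be a diffeomorphism when $k>0$. Gompf \cite{G1} showed that a symplectic structure puts no restriction on the fundamental group of a 4-manifold. The theorem says that, after stabilization, it puts none on the homeomorphism type together with the symplectic class, beyond these two obvious ones. We deduce:
\begin{enumerate}
\item A finitely presented group $G$ is the fundamental group of a closed symplectically aspherical manifold of dimension at least 4 if and only if some $\alpha\in H^2(G;\RR)$ has $\alpha^2\ne0$ (Theorem \ref{groups}). This solves the realization problem studied in \cite{IKRT,KRT1,KRT2}.
\item For such a group, symplectically aspherical 4-manifolds occur with every signature and, for each signature, with every large admissible Euler characteristic (Theorem \ref{groups}).
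\item For every closed oriented smooth $M$, the manifold $M\#k(\CP^2\#\bCP^2)$ has infinitely many smooth structures for all large $k$ of the above parity (Corollary \ref{exotic}).
\end{enumerate}

The proof starts from a Lefschetz fibration which maps to $M$ with degree one. Thurston's construction gives a symplectic form in the class $a+K\PD[F]$, where $F$ is the fiber and $K$ is large. The main point is to get rid of $K$. We discard nearly all of the base and replace it by a surface of high genus carrying a flat bundle, whose volume can be chosen freely. Luttinger surgery then kills the new loops without changing the class. In the topological category, each handle of the base turns out to contribute only copies of $S^2\times S^2$.

Unlike the examples of \cite{BK}, these manifolds are not small, and the proof gives no estimate for $k$. We also do not treat the finer question in which only $S^2\times S^2$ summands are allowed.

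\section{Some topology}\label{top}

Manifolds are compact, connected and oriented, and cohomology has real coefficients. Lefschetz fibrations have at most one critical point in each fiber, and are called {\em achiral} if negative critical points are permitted. For a surface $N$ we write $\Mod(N)$ for its mapping class group relative to the boundary, and $\tau_d$ for the positive Dehn twist about $d$. Fix $M$ and $a$ with $a^2>0$.

We will use three known facts.
\begin{enumerate}
\item[(A)] $M$ is the union, along their boundaries, of two achiral Lefschetz fibrations over the disc which have the same bounded fiber $P$ and induce the same open book. This is shown in the proof of \cite[Theorem 1]{EF}; see also \cite{Bay}.
\item[(B)] $\Mod(N)$ is perfect if $N$ has genus at least 3 (see \cite{Kor}).
\item[(C)] There is a genus 3 surface bundle over a closed surface which has signature 4 and a section of square zero \cite{EKKOS}. Reversing the orientation of the base gives signature $-4$.
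\end{enumerate}

\subsection{An achiral fibration over $M$}
By (A) we can write
$$M=E\cup(\partial P\times B^3),$$
where $E\to S^2$ is an achiral Lefschetz fibration with fiber $P$ and boundary $\partial P\times S^2$. In particular $\pi_1(P)\to\pi_1(M)$ is onto.

Suppose $P'$ is a surface with $\partial P'=-\partial P$, and $\phi:P'\to M$ is a map which restricts on the boundary to the inclusion of $\partial P\times\{0\}$. Then
$$Z=E\cup(P'\times S^2)$$
is a closed achiral Lefschetz fibration with fiber $F_0=P\cup P'$. Define $f:Z\to M$ to be the identity on $E$, the radial collapse of a collar $\partial P\times S^2\times[0,1]$ onto $\partial P\times B^3$, and the projection to $P'$ followed by $\phi$ on the rest. This map has degree one.

Begin with $P'$ a mirror copy of $P$, mapped onto a fiber of $E$ extended radially to $\partial P\times\{0\}$. Then $\phi$ is onto on $\pi_1$ and $f_*[F_0]=0$. Since $a\neq0$, we may take the connected sum of $P'$ with a closed surface mapping to $M$ and so arrange that $\langle a,f_*[F_0]\rangle>0$.

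Next choose disjoint arcs which cut $P$ into a disc. Close up each of them by an arc in $P'$ to a loop which is nullhomotopic in $M$. Add finitely many loops in $P'$ which normally generate the kernel of $\pi_1(P')\to\pi_1(M)$. Together these loops normally generate the kernel of $\pi_1(F_0)\to\pi_1(M)$, because killing the first family leaves a quotient of $\pi_1(P')$. We take the loops generically immersed, each with at least one self-crossing. All self-crossings lie in $P'$.

Following \cite{ABKP}, make $\phi$ constant near each self-crossing, add a handle to $P'$ there, and lead one strand over the handle. Each loop becomes simple and non-separating. Finally, away from the loops, add to $P'$ a one-holed genus 3 surface $H$ on which $\phi$ is constant. Include in the list the standard generating curves of $H$ and of the new handles. We now have non-separating simple closed curves
$$d_1,\dots,d_n\subset F_0$$
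which normally generate the kernel of $\pi_1(F_0)\to\pi_1(M)$. Each of them either lies in $H$ or misses $H$.

\subsection{A simply connected piece}\label{piece}
A generic pencil of plane quartics gives a genus 3 Lefschetz fibration of $R=\CP^2\#16\bCP^2$ with 27 singular fibers, all irreducible. The exceptional spheres are sections. Let $\Omega_0\to S^2$ be the complement of a tubular neighborhood of one of them. Its fiber $Q$ is a one-holed genus 3 surface. Choose a disc $D_0\subset S^2$ containing the 27 critical values, and identify the rest of $\Omega_0$ with $Q\times(S^2-D_0)$.

The part $\Omega_0|_{D_0}$ is simply connected. Indeed, it is the exterior of a smooth curve in $\CP^2\#15\bCP^2$ which meets each of the remaining exceptional spheres once.

Take a section $\{z\}\times S^2\subset P'\times S^2$ of $Z$, where $z$ lies off $H$ and the $d_i$, and make $\phi$ constant near $z$. Blow up a point of this section using the opposite orientation. This gives an achiral fibration of $Z\#\CP^2$ with one more critical point and a section of square $+1$. Remove a neighborhood of this section and glue in $\Omega_0$ fiberwise, with $D_0$ placed away from the other critical values. Extend $f$ by a constant over $\Omega_0$.

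The result is an achiral Lefschetz fibration with a degree one map to $M$. Its fiber $F$ contains $H$ and $Q$ as disjoint subsurfaces. Let $g$ be the genus of $F$; it will not change again. The kernel of $\pi_1(F)\to\pi_1(M)$ is normally generated by the $d_i$ and $\pi_1(Q)$.

\subsection{Trading critical points for handles}
Let $\Delta$ be a disc in the base which misses $D_0$, and let $N\subset F-Q$ be a subsurface. Suppose that the fibration over $\Delta$ has the form
$$\big((F-N)\times\Delta\big)\cup Z_N,$$
where $Z_N$ has fiber $N$, and that $f|_{Z_N}$ is nullhomotopic. After a homotopy supported near $Z_N$, we may assume $f$ is constant on $Z_N$.

Let $Z_N'$ be any Lefschetz fibration with fiber $N$, over a surface $S'$ with one boundary circle, which has the same boundary monodromy in $\Mod(N)$ as $Z_N$. Replace the part over $\Delta$ by $((F-N)\times S')\cup Z_N'$. Define the new map to $M$ to be constant on $Z_N'$, and on $(F-N)\times S'$ to be $f$ preceded by a pinch map $S'\to\Delta$. It still has degree one, and it is constant on $Q\times S'$. We use this move in three ways, over pairwise disjoint discs.

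\begin{enumerate}
\item[(i)] {\em Removing a critical point outside $\Omega_0$.} Its vanishing cycle $d$ misses $H\cup Q$. Let $N$ be a neighborhood of the union of $d$, $H$, and an arc joining them. Then $Z_N\simeq N\cup_dD^2$ is homotopy equivalent to $H$. So $f|_{Z_N}$ is nullhomotopic. By (B), $\tau_d^{\pm1}$ is a product of commutators in $\Mod(N)$, and we may take $Z'_N$ to be a bundle.

\item[(ii)] {\em Creating a positive critical point with vanishing cycle $d_i$.} Let $\Delta$ contain no critical values. Put $N=H$ if $d_i\subset H$, and otherwise define $N$ as in (i). Then $Z_N=N\times\Delta$ is homotopy equivalent to a graph whose fundamental group dies in $M$. By (B), the identity of $\Mod(N)$ is the product of $\tau_{d_i}$ and some commutators. This defines $Z_N'$.

\item[(iii)] {\em Changing the signature by $\pm4$.} Let $\Delta$ contain no critical values and put $N=H$. Take for $Z'_N$ a bundle from (C) with neighborhoods of a fiber and of the section removed. The effect on the signature follows from Novikov additivity.
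\end{enumerate}

Apply (i) to all critical points outside $\Omega_0$, and (ii) to each $d_i$. We obtain an honest Lefschetz fibration. Its Euler characteristic is congruent modulo $4(g-1)$ to the number of critical points, so by repeating (ii) we can give it any residue $e_0$. The fiber is non-zero in real homology. Hence the total space is symplectic \cite[Theorem 10.2.18]{GS} and satisfies $e+\sigma\equiv0\pmod 4$. If $e_0+\sigma(M)\equiv0\pmod4$, move (iii) therefore lets us make the signature equal to $\sigma(M)$.

The next proposition records what has been built.

\begin{prop}\label{fib}
There is an integer $g\geq 6$ with the following property. For each $e_0$ with $e_0+\sigma(M)\equiv0\pmod4$, there are a genus $g$ Lefschetz fibration $p:X_0\to S_0$ over a closed surface of positive genus, with fiber $F$, and a smooth degree one map $f:X_0\to M$ such that:
\begin{enumerate}
\item All vanishing cycles are non-separating, and $\langle f^*a,[F]\rangle>0$.
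\item The map $\pi_1(F)\to\pi_1(M)$ is onto, and its kernel dies in $\pi_1(X_0)$.
\item The map $f$ is constant on a subfibration $\Omega\to S_0$ with fiber $Q$. This subfibration equals $\Omega_0|_{D_0}$ over a disc $D_0$, and is a product over $S_0-D_0$.
\item $\sigma(X_0)=\sigma(M)$ and $e(X_0)\equiv e_0\pmod{4(g-1)}$.\qed
\end{enumerate}
\end{prop}

\section{The symplectic manifolds $X_j$}\label{symp}

Choose a disc $\Delta\subset S_0-D_0$ without critical values. We may assume that on $F\times\Delta$ the map $f$ factors through the projection to $F$. Add $j$ handles to $\Delta$, producing a surface $S_j$, and extend the fibration over them as a product. Call the result $p:X_j\to S_j$. It inherits a map $f$ and a subfibration $\Omega$ satisfying (1)--(4), and
$$e(X_j)=e(X_0)+4j(g-1).$$

By the {\em handles} of $S_j$ we mean disjoint one-holed tori $U_i\subset S_j-D_0$ which contain no critical values and have planar complement. We take these to be a fixed such collection in $S_0$ together with the $j$ new handles. Let $x_i,y_i\subset U_i$ be simple closed curves meeting once. Fix disjoint parallel non-separating curves $c,c'\subset Q$, and a curve $b\subset Q$ meeting each of them once. The tori
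$$T_i=c\times x_i,\qquad T_i'=c'\times y_i$$
lie in $Q\times U_i\subset\Omega$ and are pairwise disjoint.

\begin{lem}\label{thurston}
For large $K$ there is a symplectic form $\omega_0$ on $X_0$, in the class $f^*a+K\PD[F]$, for which the regular fibers are symplectic and all $T_i,T_i'$ are Lagrangian.
\end{lem}

\begin{proof}
We follow the proof of \cite[Theorem 10.2.18]{GS}, taking extra care near the tori. Let $\zeta$ be the pullback by $f$ of a form representing $a$. It vanishes on $\Omega$. The cited proof covers $S_0$ by discs $W_\ell$ and finds closed forms $\zeta+d\theta_\ell$ on $p^{-1}(W_\ell)$ which are positive on the fibers and standard near the critical points. For a suitable partition of unity $\rho_\ell$, an area form $\beta$ of total area one, and large $K$, the form
$$\omega_0=\zeta+d\Big(\sum(\rho_\ell\circ p)\,\theta_\ell\Big)+Kp^*\beta$$
is symplectic and has symplectic fibers.

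Fix an area form $\omega_F$ on $F$ of area $\langle f^*a,[F]\rangle$, and a primitive $\lambda$ of $\omega_F|_Q$. Choose the cover so that each $W_\ell$ meeting a small neighborhood of the curves $x_i,y_i$ lies in a handle. Over such a disc, extend the trivialization of $\Omega$ to the whole fiber and take $\zeta+d\theta_\ell=\omega_F$. Then $\theta_\ell-\lambda$ is closed on $Q\times W_\ell$. Since $H^1(F)\to H^1(Q)$ is onto, we can change $\theta_\ell$ by a closed form so that $\theta_\ell=\lambda$ there. It follows that $\omega_0=\omega_F+Kp^*\beta$ near $Q\times(x_i\cup y_i)$, so the tori are Lagrangian.
\end{proof}

We now remove the term $K\PD[F]$. The use of Banyaga's theorem to extend a flat structure over added handles is taken from \cite{KM}.

\begin{prop}\label{flat}
For all large $j$, the manifold $X_j$ has a symplectic form $\omega$ with $[\omega]=f^*a$ for which all $T_i,T_i'$ are Lagrangian.
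\end{prop}

\begin{proof}
Choose a connected graph in $S_0-\Delta$ which contains all critical values and all the curves $x_i,y_i$ of $S_0$, and whose complement is an open disc. Its preimage in $X_0$ has measure zero. So the graph has a regular neighborhood $B$ with
\begin{equation}\label{thin}
\int_{p^{-1}(B)}\omega_0^2<a^2 .
\end{equation}
Let $D\supset\Delta$ be the closure of $S_0-B$, and extend the trivialization over $\Delta$ to $D$. Then
$$X_j=p^{-1}(B)\cup(F\times D^{(j)}),$$
where $D^{(j)}$ is $D$ with $j$ handles added. We keep $\omega_0$ on $p^{-1}(B)$ and build a new form on the second piece.

Identify $F$ with the fiber over a point of $\partial D$, and now write $\omega_F$ for the restriction of $\omega_0$ to it. Let $\psi$ be the holonomy of $\omega_0$ around $\partial D$. As a 3-manifold with a 2-form, $p^{-1}(\partial D)$ is the mapping torus of $\psi$ with the form induced by $\omega_F$. Since $\omega_0$ extends over $p^{-1}(D)$ as a closed form with symplectic fibers, $\psi$ lies in $\Ham(F,\omega_F)$ \cite[Chapter 6]{MS}.

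Pick non-commuting $u,v\in\Ham(F,\omega_F)$, generated by Hamiltonians supported in a disc disjoint from $Q$. The group $\Ham(F,\omega_F)$ is simple \cite{Ban}. So for some $m$ we can write
$$\psi=\prod_{i=1}^m\gamma_i[u_i,v_i]\gamma_i^{-1},\qquad \gamma_i\in\Ham(F,\omega_F),\quad\{u_i,v_i\}=\{u,v\}.$$
For $j\ge m$, put $u_i=v_i=\gamma_i=1$ when $m<i\le j$. Let $L\to D^{(j)}$ be the flat $F$-bundle whose holonomies on the $i$th handle are $\gamma_iu_i\gamma_i^{-1}$ and $\gamma_iv_i\gamma_i^{-1}$. The form $\omega_F$ induces a closed 2-form $\eta$ on $L$ with $\eta^2=0$. By construction $(\partial L,\eta)$ is identified with $(p^{-1}(\partial D),\omega_0)$.

We next trivialize $L$. Over the $i$th handle, the map $\gamma_i$ identifies $L$ with the flat bundle having holonomies $u_i,v_i$. Trivialize this bundle by Hamiltonian isotopies supported away from $Q$. Join these trivializations to the base fiber along arcs, using Hamiltonian isotopies from the $\gamma_i$ to the identity. Since $D^{(j)}$ retracts to the union of the handles and the arcs, we get $L\cong F\times D^{(j)}$. On the boundary this differs from our original trivialization by a loop in $\Diff_0(F)$. That group is contractible \cite{EE}, so the difference can be removed in a collar. In the resulting trivialization, $\eta=\omega_F$ on $Q\times U_i$ for each new handle $U_i$. Moreover $[\eta]$ is the pullback of $[\omega_F]$, because the isotopies we used have zero flux.

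For any area form $\beta'$ on $D^{(j)}$, the form $\eta+p^*\beta'$ is symplectic and makes the new tori Lagrangian. It has the same pullback to the boundary as $\omega_0$. By the neighborhood theorem for hypersurfaces, the two forms glue to a symplectic form $\omega$ on $X_j$. We have
$$\int_L(\eta+p^*\beta')^2=2\,\langle f^*a,[F]\rangle\int_{D^{(j)}}\beta',$$
and this takes every positive value as $\beta'$ varies. By \eqref{thin} we may choose $\beta'$ so that $[\omega]^2=a^2$.

It remains to compute the class. The difference $[\omega]-f^*a$ vanishes on $p^{-1}(B)$, where $\PD[F]$ is zero. It also vanishes on $F\times D^{(j)}$, where both classes are pulled back from $F$. So it lies in the image of the Mayer--Vietoris map from $H^1(F\times\partial D)$. Classes coming from $H^1(F)$ extend over $F\times D^{(j)}$, so that image is spanned by $\PD[F]$. Thus $[\omega]=f^*a+t\PD[F]$ for some $t$. Since $f$ has degree one,
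$$a^2=[\omega]^2=a^2+2t\langle f^*a,[F]\rangle .$$
Hence $t=0$.
\end{proof}

\section{Modifying $X_j$ by Luttinger surgery}\label{lutt}

Frame the tori by the product structure of $Q\times U_i$. For the forms constructed above this is the Lagrangian framing, since the parallel product tori are Lagrangian. Let $\mu_i,\mu_i'$ be the meridians of $T_i,T_i'$. By {\em surgery of type $n$} on $T_i$ we mean regluing its neighborhood so that $x_i+n\mu_i$ bounds a disc. For $T_i'$ we use the curve $y_i+n\mu_i'$.

Surgery of type 1 is Luttinger surgery. It produces a symplectic form which agrees with the old one away from the torus \cite{ADK}. Surgeries of every type preserve $e$ and $\sigma$. They take place in $\Omega$, so $f$ extends by a constant over the reglued pieces.

For a handle $U_i$, let $V_i$ be the part of $\Omega$ lying over the union of $D_0$, $U_i$, and a band which joins them and misses the other handles.

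\begin{lem}\label{sc}
Surgeries of arbitrary types on all the $T_i$ and $T_i'$ make $\Omega$ simply connected. Surgeries of arbitrary types on $T_i$ and $T_i'$ make $V_i$ simply connected. In both cases the meridians are nullhomotopic in the complement of the tori.
\end{lem}

\begin{proof}
Let $y_i^+$ be a parallel copy of $y_i$. The torus $b\times y_i^+$ meets $T_i$ transversely once and misses the other surgery tori. So $\mu_i$ is conjugate to a commutator of its two coordinate circles. A point of $y_i^+$ can be joined to $D_0$ by a path which avoids all the curves $x_\ell,y_\ell$. Hence the circle $b$ is freely homotopic, in the complement of the tori, into the simply connected manifold $\Omega_0|_{D_0}$. Thus $\mu_i=1$. The same argument with $b\times x_i^+$ gives $\mu_i'=1$.

Removing the tori therefore does not change the fundamental group of $\Omega$ or of $V_i$. As $\pi_1(Q)$ dies over $D_0$, this group is that of the base. The surgeries kill its generators $x_i,y_i$.
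\end{proof}

Let $X_j'$ be the result of Luttinger surgery on all the tori of $X_j$. The group $\pi_1(X_j)$ is generated by $\pi_1(F)$ and $\pi_1(\Omega)$. By Lemma \ref{sc}, $\pi_1(X_j')$ is a quotient of $\pi_1(X_j)$ in which $\pi_1(\Omega)$ dies. So $\pi_1(F)\to\pi_1(X_j')$ is onto, and Proposition \ref{fib}(2) shows that $f_*:\pi_1(X_j')\to\pi_1(M)$ is an isomorphism.

Now let $j$ be large, and let $\omega'$ be the symplectic form on $X_j'$ obtained from Proposition \ref{flat}. The classes $[\omega']$ and $f^*a$ agree on the exterior $X^\circ$ of the tori. Consider the exact sequence
$$H^1(X^\circ)\to H^2(X_j',X^\circ)\to H^2(X_j')\to H^2(X^\circ).$$
The second group has one summand $\RR$ for each torus, and the first map is evaluation on the curves $x_i+\mu_i$ and $y_i+\mu_i'$. These curves project to a basis of $H_1(S_j)$, so the first map is onto. The last map is therefore injective, and $[\omega']=f^*a$.

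Finally, $X_j$ is a relatively minimal Lefschetz fibration over a surface of positive genus, so it is minimal \cite{St}. Luttinger surgery preserves minimality \cite[Proposition 3.1]{HL}. We have proved the following.

\begin{thm}\label{dom}
For large $j$, $(X_j',\omega')$ is a minimal symplectic 4-manifold with
$$\sigma(X_j')=\sigma(M),\qquad e(X_j')=e(X_0)+4j(g-1).$$
The map $f:X_j'\to M$ has degree one, induces an isomorphism of fundamental groups, and satisfies $f^*a=[\omega']$.\qed
\end{thm}

Fine and Panov \cite{FP} showed that every closed oriented manifold of even dimension receives a map of positive degree from a symplectic manifold. To our knowledge the 4-dimensional case goes back to Gompf. Theorem \ref{dom} adds control of the fundamental group and of the symplectic class. For other uses of Luttinger surgery to kill the base of a fibration, see \cite{FPS,BH}.

\section{The homeomorphism type}\label{homeo}

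Since $\pi_1(M)$ is arbitrary, we apply Freedman's theory only inside the simply connected pieces of Lemma \ref{sc}. We use the following case of Boyer's classification \cite[Theorem 0.7 and Proposition 0.8]{Boy}.

\smallskip
{\em Let $V$ and $V'$ be simply connected smooth 4-manifolds with the same connected boundary $Y$, where $H_1(Y;\ZZ)$ is torsion free. If their intersection forms are odd and isomorphic, then the identity of $Y$ extends to a homeomorphism $V\to V'$.}
\smallskip

\noindent Here each form is the sum of its radical $H_2(Y;\ZZ)$ and a unimodular form. So there is an isometry which is the identity on $H_2(Y;\ZZ)$, and this is Boyer's compatibility condition.

\begin{lem}\label{local}
The manifolds obtained from $V_i$ by surgeries of arbitrary types on $T_i$ and $T_i'$ have odd intersection forms, and they are all homeomorphic relative to the boundary.
\end{lem}

\begin{proof}
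Form the fiber sum of $R$ with the product of a genus 3 surface and a torus. It has signature $-15$, and $V_i$ is the exterior in it of the union of a fiber and a section of square $-1$. These two surfaces have unimodular intersection matrix of signature zero. Hence $\sigma(V_i)=-15$ and $H_1(\partial V_i;\ZZ)=\ZZ^8$. Also $e(V_i)=(-5)(-1)+27=32$.

After the surgeries the manifold is simply connected, so $b_2=31$. The unimodular part of its form has rank 23 and signature $-15$. It is indefinite, and it is odd because the signature is not divisible by 8. Thus it is $4\langle1\rangle\oplus19\langle-1\rangle$ for all types, and Boyer's theorem applies.
\end{proof}

Call a map $f:X\to M$ from a closed 4-manifold {\em full} if it is an isomorphism on $\pi_1$ and
$$(f_*,w_2):\pi_2(X)\to\pi_2(M)\oplus\ZZ/2$$
is onto. A degree one map which is an isomorphism on $\pi_1$ is onto on $\pi_2$ \cite[Lemma 2.2]{W}. By Lemma \ref{local}, $X_j'$ contains a sphere of odd square on which $f$ is constant. So $f:X_j'\to M$ is full for every $j$. The collapse map $M\#\CP^2\#\bCP^2\to M$ is full as well.

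\begin{lem}\label{circles}
Let $f:X\to M$ be full, and let $Y$ be obtained from $X$ by surgery on $r$ circles. Suppose that $f$ extends over the trace of the surgeries. Then $Y$ is diffeomorphic to $X\#r(S^2\times S^2)$, in such a way that the pullback of $a$ to $Y$ is $f^*a$ extended by zero.
\end{lem}

\begin{proof}
Each circle is nullhomotopic in $M$, hence in $X$. A nullhomotopy together with the core of the 2-handle is a sphere in the trace. By fullness we can choose the nullhomotopy so that this sphere is trivial in $\pi_2(M)$ and $w_2$ vanishes on it. Push double points off the boundaries to make the nullhomotopies disjoint embedded discs.

Each surgery then takes place in a ball and adds an $S^2$-bundle over $S^2$. The second homology of that summand is generated by the belt sphere and the sphere just described. Both $w_2$ and the pullback of $a$ vanish on these two spheres.
\end{proof}

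\begin{prop}\label{handle}
There is an orientation preserving homeomorphism
$$X_{j+1}'\cong X_j'\#(2g-2)(S^2\times S^2)$$
under which $f^*a$ corresponds to $f^*a$ extended by zero.
\end{prop}

\begin{proof}
Let $U$ be the last handle, with curves $x,y$. Let $Y$ be obtained from $X_{j+1}$ by surgeries of type 0 on $c\times x$ and $c'\times y$, and Luttinger surgery on all other tori. By Lemma \ref{local} there is a homeomorphism $X'_{j+1}\to Y$ which is the identity outside a region where $f$ is constant. It therefore commutes with the maps to $M$.

We will pass from $Y$ to $X_j'$ by surgery on $2g-2$ spheres. Regard $C=D^2\times I$ as a 3-dimensional 2-handle attached to $U$ along $x$. It compresses $U$ to a disc $U_0$. Let $A,A'\subset Q$ be disjoint annuli around $c,c'$, and let $F^-$ be the closure of $F-A'$. Starting from $F\times U$, carry out three steps.

First do the surgery on $c'\times y$, which takes place inside $A'\times U$.

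Second, attach $A\times C$. This is the product of a circle with a 4-dimensional 2-handle attached along $x$ with the product framing. So it performs the surgery of type 0 on $c\times x$, and we have reached $Y$.

Third, attach the rest of $F^-\times C$. The surface $F^-$ is obtained from $A$ by adding $2g-2$ one-handles, so this step attaches $2g-2$ five-dimensional 3-handles.

The 4-manifold we end with is the union of $F^-\times U_0$ and the surgered copy of
$$(A'\times U)\cup(\partial A'\times C)=S^1\times J,\qquad J=([0,1]\times U)\cup(\{0,1\}\times C).$$
Here $J$ is a punctured $S^1\times S^2$, whose 2-sphere is formed by the cores of the two copies of $C$ and the annulus $[0,1]\times x$. The curve $\{\frac12\}\times y$ meets this sphere once. The first step is the product of a circle with an integral surgery on this curve, and so it turns $J$ into a 3-ball. That ball can be identified with $[0,1]\times U_0$ relative to its boundary. Altogether $F\times U$ has been replaced by $F\times U_0$, and we have reached $X_j'$.

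Read backwards, the third step obtains $Y$ from $X_j'$ by surgery on $2g-2$ circles. Over $U$ the map $f$ factors through $F$, so it extends over the trace. Now apply Lemma \ref{circles}.
\end{proof}

The last ingredient is Kreck's stable classification argument \cite{Kr}, which we recall in order to follow the class $a$. Put $M_1=M\#\CP^2\#\bCP^2$ and fix $j$. The oriented bordism group $\Omega_4(M)\cong\ZZ\oplus H_4(M;\ZZ)$ is detected by signature and degree. So there is a connected bordism $W\to M$ from $X_j'$ to $M_1$. Surgery on finitely many circles makes $\pi_1(W)\to\pi_1(M)$ an isomorphism. Both ends then include by isomorphisms on $\pi_1$, and handle trading leaves only handles of index 2 and 3. Applying Lemma \ref{circles} from each end to the middle level, we find a diffeomorphism
$$X_j'\#r(S^2\times S^2)\cong M_1\#s(S^2\times S^2)$$
which matches the pullbacks of $a$. The same holds after any further stabilization.

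By Proposition \ref{handle}, once $n(2g-2)\ge r$ the manifold $X'_{j+n}$ is homeomorphic to a connected sum of $M_1$ with copies of $S^2\times S^2$, with $f^*a$ corresponding to $a$. Since $\CP^2\#(S^2\times S^2)\cong2\CP^2\#\bCP^2$, this sum is $M\#k(\CP^2\#\bCP^2)$, where $e(M)+2k=e(X'_{j+n})$.

As $n$ varies, $e(X'_{j+n})$ takes all large values congruent to $e_0$ modulo $4(g-1)$. Letting $e_0$ run over the finitely many residues allowed in Proposition \ref{fib}, and using Theorem \ref{dom}, we arrive at the main result.

\begin{thm}\label{main}
Let $M$ be a closed oriented smooth 4-manifold and let $a\in H^2(M;\RR)$ satisfy $a^2>0$. For all large $k$ with $e(M)+\sigma(M)+2k\equiv0\pmod4$, there are a minimal symplectic 4-manifold $(X,\omega)$ and an orientation preserving homeomorphism $h:X\to M\#k(\CP^2\#\bCP^2)$ with $[\omega]=h^*a$.\qed
\end{thm}

\section{Applications}

\subsection{Symplectically aspherical groups}
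A closed symplectic manifold is {\em symplectically aspherical} if $[\omega]$ vanishes on $\pi_2$. Gompf \cite{G2} gave examples with $\pi_2\neq0$. Ib\'a\~nez, K\c{e}dra, Rudyak and Tralle \cite{IKRT} took up the question of which fundamental groups occur. The abelian ones were found in \cite{KRT1}: they are $\ZZ^2$ and the finitely generated abelian groups of rank at least 4. See \cite{KRT2} for a survey.

The constructions of symplectic manifolds with arbitrary fundamental group in \cite{G1,BK0,BK} do not help with this question. They kill loops by summing along symplectic tori, and those tori become spherical classes of positive area.

\begin{thm}\label{groups}
For a finitely presented group $G$ the following are equivalent.
\begin{enumerate}
\item There is a class $\alpha\in H^2(G;\RR)$ with $\alpha^2\ne0$.
\item $G$ is the fundamental group of a closed symplectically aspherical manifold of dimension at least 4.
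\item For every $\sigma\in\ZZ$ and every sufficiently large $e$ with $e+\sigma\equiv0\pmod4$, $G$ is the fundamental group of a closed symplectically aspherical 4-manifold with signature $\sigma$ and Euler characteristic $e$.
\end{enumerate}
In (3) the symplectic class can be taken to be the pullback of any $\alpha$ as in (1).
\end{thm}

\begin{proof}
Clearly (3) implies (2). Assume (2). By Hopf's exact sequence, a class which vanishes on $\pi_2$ is pulled back from some $\alpha\in H^2(G;\RR)$. Since $[\omega]^2\ne0$, we get (1).

Assume (1), and choose $z\in H_4(G;\ZZ)$ with $\langle\alpha^2,z\rangle>0$. Represent $z$ by a map $q:M\to K(G,1)$ from a closed oriented 4-manifold. After connected sums with copies of $S^1\times S^3$ and finitely many surgeries on circles, $q$ is an isomorphism on $\pi_1$. After connected sums with copies of $\CP^2$ or $\bCP^2$, the signature of $M$ is $\sigma$. Now apply Theorem \ref{main} with $a=q^*\alpha$. The resulting symplectic class is pulled back from $K(G,1)$, so it vanishes on spheres.
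\end{proof}

For example, all of the following groups occur.
\begin{itemize}
\item Every finitely presented group which retracts onto a group satisfying (1). This includes the free product $\ZZ^4*\Gamma$ for every finitely presented $\Gamma$.
\item The fundamental group of every closed oriented aspherical 4-manifold with $b_2>0$, and in particular of every such hyperbolic manifold.
\item Thompson's infinite simple group $T$, whose Euler class has non-zero square \cite{GhS}. So a symplectically aspherical 4-manifold can have simple fundamental group.
\end{itemize}

\subsection{Smooth structures}
Varying the type of a single surgery, as in \cite{FPS}, gives infinite families.

\begin{cor}\label{exotic}
Let $M$ be any closed oriented smooth 4-manifold. For all large $k$ with $e(M)+\sigma(M)+2k\equiv0\pmod4$, infinitely many pairwise non-diffeomorphic manifolds are homeomorphic to $M\#k(\CP^2\#\bCP^2)$.
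\end{cor}

\begin{proof}
After one stabilization we may assume that $M$ has a class of positive square. Let $X_j'$ be the manifold used in the proof of Theorem \ref{main}. It has $b^+>1$. Let $Y_n$ be obtained in the same way, but with surgery of type $n$ on $T_1$. By Lemma \ref{local} all the $Y_n$ are homeomorphic to $Y_1=X_j'$.

Let $Y_\infty$ be the symplectic manifold in which no surgery is done on $T_1$, and restrict its canonical spin$^c$ structure to the exterior of $T_1$. By \cite{MMS}, the sum of the Seiberg--Witten invariants of all extensions of this structure over a filling is, up to sign, a linear function of the filling curve.

For $Y_\infty$ the extensions differ by multiples of $\PD[T_1]$. Since $T_1$ is Lagrangian, Taubes's theorems \cite{T1,T2} show that only the canonical structure contributes, and the sum is $\pm1$. For $Y_n$ there is just one extension, because an integral class pulled back from the base takes the value one on $x_1+n\mu_1$. Hence $Y_n$ has a Seiberg--Witten invariant of absolute value $|n+n_0|$, with $n_0$ independent of $n$. Each manifold has only finitely many non-zero invariants, so infinitely many of the $Y_n$ are distinct.
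\end{proof}

\end{document}
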